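\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\kk}{\Bbbk}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\rS}{\mathrm{S}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\del}{\partial}
\newcommand{\tQ}{\widetilde{Q}}
\newcommand{\tD}{\widetilde{D}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Ger}{\mathrm{Ger}}
\newcommand{\Pol}{\mathrm{Pol}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\hkr}{hkr}

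\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title[Quantization of pre-CY algebras]{Deformation quantization of pre-Calabi-Yau algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a noncommutative analogue of Kontsevich's formality theorem for every homologically smooth dg algebra $A$ in characteristic zero. It is an $L_\infty$-morphism from the noncommutative polyvector fields on $A$ to the Hochschild cochains of any symmetric power of $A$, with one central variable adjoined for each cyclic homology class that does not lift to periodic cyclic homology. No variables are needed when the Hodge-to-de Rham spectral sequence degenerates. In particular, every pre-Calabi-Yau structure on a smooth and proper algebra has a quantization. In general the variables cannot be omitted. For a smooth Calabi-Yau algebra we identify the first obstruction with the class appearing in Kontsevich's generalized degeneration conjecture, and we deduce that some smooth Calabi-Yau algebras have no quantization.
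\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Poisson bivector on a manifold is a first-order deformation of its algebra of functions, and Kontsevich's formality theorem \cite{Kon} implies that this deformation extends to all orders. That theorem takes the form of an $L_\infty$-morphism from polyvector fields to Hochschild cochains.

Kontsevich, Takeda and Vlassopoulos \cite{KTV} proposed \emph{pre-Calabi-Yau structures} as the Poisson structures of noncommutative geometry. A pre-CY structure of dimension $d$ on a dg algebra $(A,\mu)$ is a solution $m=\mu+m_{(2)}+m_{(3)}+\cdots$ of a Maurer-Cartan equation, in which $m_{(k)}$ is a Hochschild cochain with $k$ cyclically arranged outputs. For even $d$ these cochains form, up to regrading, one dg Lie algebra $\fp(A)$ of noncommutative polyvector fields. Smooth Calabi-Yau structures give nondegenerate examples, and anticanonical sections on varieties give degenerate ones.

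In this paper we ask whether pre-CY structures can be quantized. Since $A$ is already noncommutative, one must first decide what is to be deformed. The bivector $m_{(2)}$ is a Hochschild cocycle of $A\otimes A$ with coefficients twisted by the flip. It is therefore a first-order deformation of the symmetric powers
\[ \Sym^N A=A^{\otimes N}\rtimes\fS_N . \]
More generally, a cocycle $\phi\in\fp(A)$ with $k\le N$ outputs defines a class $\sigma_N(\phi)\in HH^*(\Sym^NA)$, obtained by placing $\phi$ on every $k$-cycle.

The answer to our question involves the graded vector space
\[ T_A=\coker\big(HP_*(A)\to HC_*(A)\big), \]
which vanishes when the Hodge-to-de Rham spectral sequence of $A$ degenerates. We write $\rS(T_A)$ for its graded symmetric algebra. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $A$ be a homologically smooth dg algebra over a field of characteristic zero. For every $N\ge1$ there is an $L_\infty$-morphism
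\[ \cU:\fp(A)\longrightarrow C^*\big(\Sym^NA\otimes\rS(T_A)\big)[1] \]
with the following linear term. If $\phi$ is a cocycle with $k\le N$ outputs, then modulo $T_A$ the class of $\cU_1(\phi)$ is $\epsilon_k\sigma_N(\phi)$ plus a correction, where $\epsilon_k$ is a nonzero constant. The correction is zero for $k=1$ and a multiple of the unit for $k=2$. In general it is supported on permutations moving fewer than $k$ letters.
\end{theorem}

Here ``modulo $T_A$'' means that we restrict the inputs to $\Sym^NA$ and set $T_A=0$ in the output.

\begin{corollary}\label{cor:quant}
If $A$ is smooth and $T_A=0$, then every pre-CY structure on $A$, of any dimension, has a quantization for every $N\ge2$. This applies to all smooth and proper dg algebras.
\end{corollary}

The hypothesis on $T_A$ cannot be dropped, even for nondegenerate structures. For smooth $A$, let $\ch(A)\in HH_*(A)\otimes HH_*(A^{op})$ be the Chern character of the diagonal bimodule, and let $B$ be Connes' operator.

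\begin{theorem}\label{thm:anomaly}
Let $A$ be a smooth Calabi-Yau algebra of even dimension, and $m$ a pre-CY structure with $m_{(2)}$ inverse to the Calabi-Yau class. The deformation $\sigma_2(m_{(2)})$ of $\Sym^2A$ extends to second order if and only if
\[ (1\otimes B)\ch(A)=0. \]
In every even dimension there are smooth Calabi-Yau algebras for which this fails.
\end{theorem}

\subsection{Definition and some examples}

\begin{definition}\label{def:quant}
Let $m$ be a pre-CY structure of even dimension $d$ on $A$, and let $\hbar$ have degree $2-d$. A \emph{quantization} of $m$ for a given $N$ is a curved $A_\infty$-deformation of $\Sym^NA$ over $\kk[[\hbar]]$ whose first-order class is $\sigma_N(m_{(2)})$.
\end{definition}

For odd $d$ the cocycle $m_{(2)}$ changes sign under the flip, so it does not give a class on $\Sym^NA$. In that case we make the same definition for $A\otimes\Cl$, where $\Cl$ is the Clifford superalgebra on one generator; see Section \ref{sec:frob}. This replaces the group algebra of $\fS_N$ by the Sergeev algebra.

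Some familiar deformations have this shape. When $A$ is the first Weyl algebra, $\Sym^NA$ deforms to the rational Cherednik algebra \cite{EG}. When $A$ describes a surface, $\Sym^NA$ describes its Hilbert scheme of points, which is deformed by a Poisson structure on the surface \cite{NS,Hit}. Corollary \ref{cor:quant} gives such a deformation for every smooth and proper noncommutative Poisson surface. It also gives one for every anticanonical section on a smooth projective variety, however singular its zero locus.

\subsection{Algebraic and geometric aspects}

A pre-CY structure induces a Poisson structure on the moduli stack of $A$-modules. We work with modules whose underlying space is the generating object $V$ of Deligne's category $\mathrm{Rep}(GL_0)$. Smoothness of $A$ makes the cotangent complex of this stack perfect, which allows us to quantize it. The endomorphisms of the tautological bundle $V^{\otimes N}$ are then deformed as well. They consist of $\Sym^NA$ together with traces of closed words, and these traces are the cyclic homology of $A$.

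The main difficulty is to remove the traces, which do not generate a Poisson ideal. Our observation is that a trace which lifts to periodic cyclic homology is a \emph{locally constant} function on the moduli stack. Differential operators are linear over locally constant functions, so such a trace can be set to zero after quantization. The traces that remain form the space $T_A$.

\subsection{Topological aspects}

The following picture is only a heuristic, and none of our proofs uses it. By \cite{KTV}, a pre-CY structure defines a partial two-dimensional field theory. A quantization should count $N$-sheeted branched covers of a disc in that theory, with $m_{(2)}$ at each branch point. When two branch points joining the same sheets collide, the cover acquires a node. The resulting boundary term is the Dehn twist of an annulus, which is the class in Theorem \ref{thm:anomaly}. The variables $T_A$ are closed strings that cancel this anomaly.

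\subsection{Relation to existing literature}

The passage from double brackets to Poisson structures on representation spaces is due to Van den Bergh \cite{VdB}, and its version for pre-CY structures to Yeung \cite{Yeu}. Safonkin \cite{Saf} proves a formality theorem for free algebras, in which all traces are kept. His framework is close to the wheeled differential operators of Ginzburg and Schedler \cite{GS}, and so is the tensor category we use.

Pridham \cite{Pri} quantizes derived Poisson stacks with perfect cotangent complex, by combining Tamarkin's method \cite{Tam} with the reversal symmetry of the Hochschild complex. Section \ref{sec:formality} is an adaptation of his argument to our tensor category. The mixed objects and their realization are borrowed from \cite{CPTVV}.

The additive structure of the Hochschild cohomology of symmetric quotient stacks was computed by Belmans, Fu and Krug \cite{BFK}. The vanishing of $(1\otimes B)\ch(A)$ for smooth $A$ is part of a conjecture of Kontsevich, which Efimov disproved \cite{Efi}. The examples in Theorem \ref{thm:anomaly} are built from his.

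\subsection{Open questions}

We do not treat algebras that fail to be smooth, and we make no uniqueness claim for $\cU$. When $T_A\ne0$, Theorem \ref{thm:anomaly} gives only the first obstruction to a quantization without extra variables. We do not know whether further ones occur.

\section{Background material}

We fix a field $\kk$ of characteristic zero and use cohomological gradings. Vector spaces may carry an additional $\ZZ/2$-grading, which is added to the degree in the Koszul sign rule; it is needed only for odd $d$. Unspecified signs follow the Koszul rule. The algebra $A$ is unital and not acyclic. Hochschild chains and cochains are normalized, which does not change the quasi-isomorphism type of any of our dg Lie algebras.

We use two standard facts. Morphisms in the homotopy category of dg Lie algebras are represented by $L_\infty$-morphisms. A quasi-isomorphism or Morita equivalence of dg algebras induces an isomorphism of the Lie algebras $C^*(-)[1]$ in that homotopy category, lifting the usual isomorphism on Hochschild cohomology \cite{Kel03}.

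\subsection{Higher Hochschild cochains and symmetric powers}\label{sec:higher}

Let $\sC=\bigoplus_{n\ge0}A[1]^{\otimes n}$ be the bar coalgebra. We write its elements as words $w=[a_1|\cdots|a_n]$. Following \cite[Sec.~3]{KTV}, a cochain with $k$ outputs is a map
\[ \phi=\phi^{(1)}\otimes\cdots\otimes\phi^{(k)}:\sC^{\otimes k}\to A^{\otimes k}. \]
The output $\phi^{(l)}$ runs from the beginning of the $l$th word to the end of the $(l-1)$th, with indices modulo $k$. Let $C^*_{(k,2)}(A)$ be the space of such cochains that are invariant under rotation, and put
\[ \fp(A)=\bigoplus_{k\ge1}C^*_{(k,2)}(A)[1]. \]
The necklace product feeds one output of a cochain into one input of another in all ways. Its commutator is the Lie bracket, and the differential is $[\mu,-]$. A pre-CY structure of even dimension $d$ has $m_{(k)}$ of degree $2+(d-2)(k-1)$, so it gives the Maurer-Cartan element
\begin{equation}\label{eq:MC}
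\sum_{k\ge2}\hbar^{k-1}m_{(k)}\in\hbar\,\fp(A)[[\hbar]].
\end{equation}

As for any finite group, we have
\[ HH^*(\Sym^NA)=\Big(\bigoplus_{g\in\fS_N}HH^*(A^{\otimes N},A^{\otimes N}g)\Big)^{\fS_N}. \]
The tensor product of $N$ bar resolutions computes the sum in parentheses by the complex $\Hom(\sC^{\otimes N},\Sym^NA)$. A cyclically ordered subset of $\{1,\dots,N\}$ of size $k$ determines a cycle $g$. Putting $\phi$ on these $k$ factors and the unit on the others gives a cochain in the summand of $g$. We define $\sigma_N(\phi)$ to be the sum over all such subsets.

\subsection{Tensoring with a Frobenius algebra}\label{sec:frob}

Let $F$ be a finite-dimensional graded algebra with a nondegenerate symmetric trace of degree zero. It has a canonical map $F^{\otimes k}\to F^{\otimes k}$, obtained by dualizing every second argument in the trace of a product of $2k$ elements. Given a cochain $\phi$ on $A$, we define a cochain $\phi_F$ on $A\otimes F$. It applies $\phi$ to the $A$-components, multiplies the $F$-components within each input word, and applies the canonical map to these $k$ products.

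Contracting two traces by the inverse of the pairing gives the trace of the spliced product. Hence $\phi\mapsto\phi_F$ preserves necklace products and takes $\mu$ to the structure map of $A\otimes F$. If the trace is odd for the additional grading, rotation acts on the canonical map by $(-1)^{k-1}$. This is the sign by which the cyclic actions of even and odd dimension differ in \cite{KTV}.

In particular, take $F=\Cl$ with its odd trace. A pre-CY structure of odd dimension on $A$ gives an element \eqref{eq:MC} for $A\otimes\Cl$, where now $\hbar$ is odd for the additional grading and thus even for the sign rule. The algebra $\Cl$ is separable and has one-dimensional Hochschild homology. So $A\otimes\Cl$ is smooth if $A$ is, and $T_{A\otimes\Cl}$ is $T_A$ with its parity reversed.

\subsection{Cyclic homology}

Let $u$ have degree two. The complex $(C_*(A)((u)),b+uB)$ computes $HP_*(A)$, and its quotient by $uC_*(A)[[u]]$ computes $HC_*(A)$. Here $b$ includes the differential of $A$. If $A$ is smooth and proper, the Hodge-to-de Rham spectral sequence degenerates \cite[Thm.~5.4]{Kal}, and therefore $T_A=0$.

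\begin{lemma}\label{lem:eta}
It is enough to prove Theorem \ref{thm:main} when there exists
\begin{equation}\label{eq:eta}
\eta\in C_*(A)[[u]]\quad\text{with}\quad(b+uB)\eta=1.
\end{equation}
\end{lemma}

\begin{proof}
Take $F=\End(\kk\oplus\kk[1])$. The supertrace identifies the negative cyclic homology of $F$ with that of $\kk$ and sends the unit to zero. So \eqref{eq:eta} holds for $F$, and hence for $A\otimes F$. Smoothness and $T_A$ are Morita invariant. If $e\in F$ is the projection onto $\kk$, the idempotent $e^{\otimes N}$ gives a Morita equivalence between $\Sym^N(A\otimes F)$ and $\Sym^NA$. Restriction to this corner takes $\sigma_N(\phi_F)$ to $\sigma_N(\phi)$. We can therefore compose the morphism for $A\otimes F$ with $\phi\mapsto\phi_F$.
\end{proof}

From now until the end of the proof of Theorem \ref{thm:main}, we assume that $A$ is smooth and satisfies \eqref{eq:eta}.

\section{The universal module and its polyvector fields}

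\subsection{Matrices of size zero}

Let $\cB$ be the free $\kk$-linear symmetric monoidal category on a dualizable object $V$ of dimension zero \cite[Sec.~10]{Del}. Its morphisms are linear combinations of oriented matchings, and a closed loop is evaluated to zero. Let $\cA$ be the category of linear presheaves on $\cB$, with the tensor product extended by colimits. The objects of $\cB$ are dualizable compact projective generators of $\cA$. The functor $\Gamma=\Hom(\mathbf 1,-)$ is exact and commutes with sums and products.

For a free graded algebra $F$ on a space $X$, put
\[ \cO(F)=\rS(X\otimes\End V),\qquad F_\natural=F/(\kk+[F,F]). \]
Each $x\in X$ gives a generic matrix $(x_{ij})\in\Gamma(\cO(F)\otimes\End V)$. Matrix indices will only be a notation for morphisms of $\cB$. Substitution of matrices makes $\cO(F)$ functorial for homomorphisms and derivations of free algebras.

We have $\Gamma((\End V)^{\otimes r})=\kk[\fS_r]$. Decomposing a permutation into cycles gives an isomorphism of algebras
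\begin{equation}\label{eq:words}
\Gamma\big(\cO(F)\otimes\End(V^{\otimes N})\big)=\Sym^NF\otimes\rS(F_\natural),
\end{equation}
natural in $F$. The elements of $F_\natural$ are traces of closed words. The empty closed word has trace zero.

\subsection{The extended cobar construction}

Let $\tQ$ be generated by symbols $\rho(w)$, linear in $w\in\sC$ and of degree $\deg w+1$. We impose $\rho[1]=1$, and $\rho(w)=0$ whenever $w$ has length at least two and contains the letter $1$. The differential is defined by
\begin{equation}\label{eq:rho}
\del\circ\rho+\rho\circ d_{\sC}+\rho\cup\rho=0,
\end{equation}
where $\rho\cup\rho$ sums over all ways of cutting a word into two possibly empty parts. A choice of complement to $1$ in $A$ presents $\tQ$ as a free graded algebra; call its space of generators $X$.

The generator $c=\rho[\,]$ is the \emph{ghost}. It satisfies $\del c+c^2=0$. The other generators span a subalgebra $Q$, which is preserved by the twisted differential $\nabla=\del+[c,-]$. With this differential, $Q$ is the usual unital cobar-bar resolution. It is semifree, and the map $Q\to A$ that sends $\rho[a]$ to $a$ and longer words to zero is a quasi-isomorphism.

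Grade $\tQ$ by the number of ghosts. Then $\del=\del_0+\del_1$, where $\del_0$ is the differential of $Q$, extended by $\del_0c=0$, and $\del_1$ adds one ghost.

\begin{definition}
A \emph{mixed object} is a graded object $M=\bigoplus_{g\in\ZZ}M_g$ of $\cA$, with $g$ called the ghost number, together with a differential $\del_0+\del_1$ such that $\del_i$ raises $g$ by $i$. A \emph{weak equivalence} is a morphism that is a quasi-isomorphism for $\del_0$. The \emph{realization} of $M$ is the complex
\[ |M|=\bigcup_a\ \prod_{g\ge-a}\Gamma(M_g). \]
\end{definition}

Realization is lax symmetric monoidal. It preserves weak equivalences, since for $\del_0$-acyclic $M$ one can find a primitive of a cycle one ghost number at a time.

Put $\cO=\cO(\tQ)$. Its polyvector fields form the mixed object
\[ \Pol=\bigoplus_{p\ge0}\Pol^p,\qquad \Pol^p=\underline{\Hom}\big(\rS^p((X\otimes\End V)[1]),\cO\big). \]
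Internal Homs are always taken to be sums of their components of fixed ghost number. The Schouten bracket makes $\Pol$ a Gerstenhaber algebra.

\subsection{From cochains to polyvector fields}

For $\phi\in C^*_{(k,2)}(A)$, define a $k$-vector field by
\begin{multline}\label{eq:hat}
\widehat\phi\big(\rho(w_1)_{i_1j_1},\dots,\rho(w_k)_{i_kj_k}\big)\\
=\sum\pm\prod_{l=1}^k\rho\big(w_l'\,[\phi^{(l)}(w_1'',\dots,w_k'')]\,w_{l-1}'''\big)_{i_lj_{l-1}}+\cdots.
\end{multline}
The sum is over all factorizations $w_l=w_l'w_l''w_l'''$. The dots stand for the same expression for the other cyclic orders of the $k$ arguments. This is Van den Bergh's formula for the cyclically equivariant map $\sC^{\otimes k}\to\sC[-1]^{\otimes k}$ that extends $\phi$ as a coderivation in each argument.

\begin{proposition}\label{prop:pol}
Formula \eqref{eq:hat} defines a morphism of dg Lie algebras $\fp(A)\to|\Pol|[1]$.
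\end{proposition}

\begin{proof}
We first work in the free algebra on all the $\rho(w)$, without the relations involving $1$.

In the composition $\widehat\phi\circ\widehat\psi$, the cochain $\phi$ is applied to a subword of one of the words $w'_l[\psi^{(l)}]w'''_{l-1}$. The terms in which this subword contains the letter $\psi^{(l)}$ add up to the polyvector field of the necklace product of $\phi$ and $\psi$. In the other terms, $\phi$ and $\psi$ act on disjoint subwords of one argument. Each such term also occurs in $\widehat\psi\circ\widehat\phi$, with the two operations performed in the other order. These terms cancel in the graded commutator, so \eqref{eq:hat} preserves brackets.

By \eqref{eq:rho}, $\del$ is the sum of $\widehat\mu$ and the derivation $\rho\mapsto-\rho\cup\rho$. We claim that the second summand commutes with $\widehat\phi$. Applied to the right side of \eqref{eq:hat}, it cuts one word to the left or to the right of its new letter. This multiplies the index $i_l$ by $\rho$ of a prefix of $w_l$, or the index $j_{l-1}$ by $\rho$ of a suffix of $w_{l-1}$. The same terms arise from first cutting an argument and then applying $\widehat\phi$ by the Leibniz rule. So \eqref{eq:hat} is a chain map.

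Finally, suppose that some $w_l$ contains the letter $1$. Either this letter is an input of $\phi$, which gives zero, or it lies in an output word of length at least two. Hence $\widehat\phi$ preserves the ideal of relations and descends to $\cO$. Its components have ghost numbers between $-k$ and $0$.
\end{proof}

\section{Formality for the universal module}\label{sec:formality}

Let $D^p\subset\underline{\Hom}(\cO^{\otimes p},\cO)$ be the mixed object of normalized polydifferential operators of finite order. Write $\delta:D^p\to D^{p+1}$ for the Hochschild differential. The total object $D=\bigoplus_pD^p[-p]$ is mixed, with $\delta$ added to $\del_0$.

By Taylor's formula, $(D^\bullet,\delta)$ is the sum over $r$ of the complexes of maps to $\cO$ from the polynomial degree $r$ part of the reduced bar complex of $\rS(X\otimes\End V)$. As a complex of Schur functors, that part is homotopy equivalent to the $r$th exterior power. So the cohomology of $\delta$ is $\Pol$, and antisymmetrization gives a weak equivalence $\hkr:\Pol\to D$.

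\begin{proposition}\label{prop:formality}
There is an $L_\infty$-morphism $|\Pol|[1]\to|D|[1]$ which sends the class of a cocycle $\pi\in|\Pol^p|$ to the class of $\hkr(\pi+\pi_{p-2}+\pi_{p-4}+\cdots)$, for some cocycles $\pi_q\in|\Pol^q|$.
\end{proposition}

\subsection{The reversal symmetry}

The operad $\Br$ of cup products and braces acts on $(D^\bullet,\delta)$. The complex $\Br(n)$ lies in degrees $1-n,\dots,0$, and the cohomology of $\Br$ is the nonunital Gerstenhaber operad $\Ger$ \cite{MS}. Reflection of planar trees is an involution of $\Br$. It is compatible with the involution of $D^\bullet$ that reverses the order of the arguments, and the latter acts on $\Pol^p$ by $(-1)^p$.

Give the product of $\Ger$ \emph{weight} $0$ and the bracket weight $-1$. The Koszul resolution $\Ger_\infty$ inherits this grading. We use the following form of the formality of the little discs operad, which comes from an even associator \cite{Tam,Pri}:
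\begin{quote}
There is a quasi-isomorphism $f:\Ger_\infty\to\Br$, inducing the identity of $\Ger$, which intertwines $(-1)^{\mathrm{weight}}$ with reflection.
\end{quote}
The $n$th generator of the $L_\infty$-suboperad has degree $3-2n$. So $f$ kills it for $n\ge3$, and the Lie structure that $f$ induces on $D$ is the usual one.

Let $\tD_p$ be the $(-1)^p$-eigenspace of reversal in the truncation
\[ D^0\to\cdots\to D^{p-1}\to\ker(\delta|_{D^p}), \]
regarded as a mixed subobject of $D$. An operation of weight $-j$ in $\Ger_\infty$ has degree at most $-j$. In case of equality it is a combination of products and brackets, and hence a cocycle. It follows that $\tD=\bigoplus_{p\ge0}\tD_p$ is a weight-graded $\Ger_\infty$-algebra, and that we have strict morphisms
\begin{equation}\label{eq:zigzag}
\Pol\longleftarrow\tD\longrightarrow D.
\end{equation}
The left one takes the top cohomology of each truncation and preserves weights. The map $\hkr$ gives a weak equivalence
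\begin{equation}\label{eq:parity}
\Pol^p\oplus\Pol^{p-2}\oplus\cdots\longrightarrow\tD_p .
\end{equation}
In particular, $\tD\to\Pol$ is a weak equivalence in weights $0$ and $1$.

\subsection{Algebras generated in weights zero and one}

Let $\cV$ be the $\infty$-category obtained from mixed objects by inverting the weak equivalences. It is stable, $\kk$-linear and presentably symmetric monoidal. Algebras in mixed objects give algebras in $\cV$, where the operads $\Ger_\infty$ and $\Ger$ have the same algebras.

Consider weight-graded Gerstenhaber algebras $G$ in $\cV$ with $G_p=0$ for $p<0$. We call $G$ \emph{polynomial} if the product map $\rS^p_{G_0^+}(G_1)\to G_p$ is an equivalence for all $p\ge1$. Here $G_0^+$ is $G_0$ with a unit adjoined, and symmetric powers are derived.

\begin{lemma}\label{lem:free}
Every such $G$ receives a morphism from a polynomial algebra $L$ which is an equivalence in weights $0$ and $1$.
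\end{lemma}

\begin{proof}
We first describe the left adjoint $\mathsf F$ of the functor $\mathsf U:G\mapsto(G_0,G_1)$. The free shifted Lie algebra on a pair $Y=(Y_0,Y_1)$ lies in weights $\le1$. Its part of negative weight is an ideal; let $\mathfrak l(Y)$ be the quotient. Lie morphisms from either of these algebras to $G$ factor uniquely through $G_0\oplus G_1$, and so they are the same as maps $Y\to\mathsf UG$. These statements hold for mapping spaces in $\cV$. Indeed, after lowering all weights by one, the objects of weight $\le0$ form a coreflective tensor subcategory, in which the objects of weight $\le-2$ form a tensor ideal.

Thus $\mathsf F(Y)=\rS^{\ge1}(\mathfrak l(Y))$. This is free as a commutative algebra on generators of weights $0$ and $1$, so it is polynomial. Let $L$ be the geometric realization of the simplicial algebra $(\mathsf{FU})^{\bullet+1}G$. Realizations of algebras are computed on underlying objects and commute with relative symmetric powers. Hence $L$ is polynomial. The augmented simplicial object splits after applying $\mathsf U$, so $\mathsf UL\simeq\mathsf UG$.
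\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:formality}]
We claim that $\Pol$ is polynomial. This can be checked after forgetting $\del_1$. The module $\Omega=\cO\otimes X\otimes\End V$ of K\"ahler differentials is then semifree, and
\[ \Omega=(\cO\otimes\kk c\otimes\End V)\ \oplus\ (\cO\otimes\End V)\otimes_{Q\otimes Q^{op}}\ker(Q\otimes Q\to Q). \]
Since $A$ is smooth, the kernel is a perfect $Q$-bimodule. So $\Omega$ is a dualizable $\cO$-module, and the symmetric powers of its shifted dual are the duals of the symmetric powers of $\Omega[1]$. These are the $\Pol^p$. Using $\cO^+=\mathbf 1\times\cO$ in place of $\cO$ does not change them. This proves the claim.

Apply Lemma \ref{lem:free} to $\tD$. The composite $L\to\tD\to\Pol$ is a map of polynomial algebras and an equivalence in weights $0$ and $1$. It is therefore an equivalence. By \eqref{eq:zigzag} we obtain a morphism of Lie algebras $\Pol[1]\simeq L[1]\to D[1]$ in $\cV$, and we take its realization. On $\Pol^p$ it factors through a section of $\tD_p\to\Pol^p$, so \eqref{eq:parity} gives the formula for the linear term.
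\end{proof}

\section{Removing the closed words}

\subsection{Locally constant traces}

Let $\Omega^\bullet\tQ$ be the algebra of noncommutative differential forms. It is free on the symbols $x$ and $\dd x$ for $x\in X$, and has total differential $\del+\dd$.

\begin{lemma}\label{lem:lift}
There is a space $W_0$ of cycles in $Q_\natural$, mapping injectively to $H^*(Q_\natural)$ with cokernel $T_A$, which has the following property. Put
\[ W=W_0\oplus\bigoplus_{j\ge1}\kk\,c^{2j-1}\subset\tQ_\natural. \]
There is a linear map $w\mapsto\widetilde w$ from $W$ to the cycles of $\prod_n(\Omega^\bullet\tQ)^n_\natural$, where $n$ is the form degree, such that the $0$-form component of $\widetilde w$ is $w$. For $w=c^{2j-1}$, each word of $\widetilde w$ contains at least $j$ letters of the form $c$ or $\dd x$.
\end{lemma}

\begin{proof}
Define $e^c$ on Hochschild chains of $Q$ by inserting ghosts in all ways:
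\[ e^c\big(a_0[a_1|\cdots|a_n]\big)=\sum\pm\,a_0[c|\cdots|c|a_1|c|\cdots|c|a_n|c|\cdots|c]. \]
It takes values in chains of $(\tQ,\del)$, completed by length. It commutes with $b$: the terms involving $\del c$ and $c^2$ cancel, and those in which $c$ multiplies some $a_i$ change $\del$ into $\nabla$. It also commutes with $B$, since both composites insert ghosts into the cyclic word and open it at an arbitrary place.

Next, the map $a_0[a_1|\cdots|a_n]\mapsto\frac1{n!}\,a_0\,\dd a_1\cdots\dd a_n$ to forms modulo commutators kills the multiplicative part of $b$ and takes $B$ to $\dd$. We therefore get a chain map
\[ \Psi:C_*(Q)((u))\longrightarrow\prod_n(\Omega^\bullet\tQ)^n_\natural , \]
which sends $u^jz$ to the form given by the length $j$ part of $e^c(z)$. In particular, $\Psi(u^j\cdot1)=\pm(\dd c)^j/j!$ for $j\ge1$, and $\Psi(u^j\cdot1)=0$ for $j\le0$. The $0$-form component of $\Psi$ factors through the standard projection from reduced cyclic chains to $Q_\natural$. This projection is a quasi-isomorphism because $Q$ is semifree \cite{FT}.

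Choose $\eta$ as in \eqref{eq:eta} for $Q$. It splits the reduced cyclic homology as
\[ H^*(Q_\natural)=HC_*(A)\oplus\bigoplus_{j\le0}\kk\,u^j\eta. \]
Take periodic cycles whose images form a basis of the image of $HP_*(A)$ in $HC_*(A)$, together with the chains $u^j\eta$ for $j\le0$. The map $\Psi$ sends all of these to cycles. Their $0$-form components span the required space $W_0$, and $\Psi$ provides the lifts.

It remains to lift the odd powers of $c$. For the total differential, $tc$ has curvature $t\,\dd c+(t^2-t)c^2$. The Chern-Simons formula gives, modulo commutators,
\[ (\dd c)^j=(\del+\dd)\,\mathrm{cs}_j,\qquad \mathrm{cs}_j=j\int_0^1c\,\big(t\,\dd c+(t^2-t)c^2\big)^{j-1}dt. \]
Hence $\mathrm{cs}_j\mp j!\,\Psi(u^j\eta)$ is a cycle for $j\ge1$. The second term consists of forms of degree at least $j$. So the $0$-form component is $c^{2j-1}$ times the nonzero number $j\int_0^1(t^2-t)^{j-1}dt$. The last assertion can be read off from these formulas.
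\end{proof}

\subsection{Jets}

Consider the free product
\[ J=\Omega^\bullet\tQ*\tQ, \]
and denote its total differential by $\del$. We mark the letters of the first factor with a circle and identify $\tQ$ with the second factor. Let $q:J\to\tQ$ send $x^\circ$ and $x$ to $x$, and $\dd x^\circ$ to zero. Let $I$ be the kernel of the composite $J\to\tQ\to\tQ/(c)=Q$.

Put $y=x^\circ-x$ for $x\in X$, and again write $\nabla=\del+[c,-]$. Since $\nabla y$ is $\dd x^\circ$ plus words of form degree zero, $J$ is free on the $x$, $y$ and $\nabla y$. Thus
\begin{equation}\label{eq:freeprod}
(J,\nabla)=Q*P,\qquad P=\kk\langle c,\,y,\,\nabla y\rangle,\qquad\nabla c=c^2,
\end{equation}
and $I$ is generated by the generators of $P$. On $J_\natural$ the differentials $\nabla$ and $\del$ agree.

We call the filtration by powers of $I$ the \emph{height}. We give $W_0$ height zero and $c^{2j-1}\in W$ height $j$, and we write a hat for completion with respect to height. Applying Lemma \ref{lem:lift} to the first factor of $J$ gives a filtered chain map $w\mapsto\widetilde w^\circ$. Define
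\[ K=\Cone\big(\widehat W\to\widehat J_\natural\big). \]

\begin{lemma}\label{lem:contract}
The complex $(I,\nabla)$ has a continuous contracting homotopy. As a filtered complex, $K=T_A\oplus K'$, where $T_A$ has height zero and $K'$ has a continuous contracting homotopy.
\end{lemma}

\begin{proof}
The augmentation ideal $\overline P$ is contractible. On powers of $c$ we use $c^{2j}\mapsto c^{2j-1}$. On the other words we use the derivation $\nabla y\mapsto y$, divided by the number of letters $y$ and $\nabla y$. This homotopy lowers height by at most one. The same derivation contracts $P_\natural$ onto the span of the $c^{2j-1}$, since even powers of $c$ are commutators.

Choose a splitting of complexes $Q=\kk\oplus\overline Q$. By \eqref{eq:freeprod}, $I$ is a sum of alternating tensor products of $\overline Q$ and $\overline P$, each containing a factor $\overline P$. This proves the first claim. Similarly,
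\[ J_\natural=Q_\natural\oplus P_\natural\oplus\bigoplus_{r\ge1}\big((\overline Q\otimes\overline P)^{\otimes r}\big)_{\ZZ/r}, \]
and averaging the homotopy over $\ZZ/r$ contracts the last sum. The same applies to $\tQ=Q*\kk\langle c\rangle$.

We now work in the additive category of complete filtered spaces and continuous maps. We have shown that the completions of both inclusions
\[ Q_\natural\oplus\bigoplus_j\kk c^{2j-1}\subset\tQ_\natural\subset J_\natural \]
are homotopy equivalences. So is the completion of the retraction $q:J_\natural\to\tQ_\natural$. Since $q(\widetilde w^\circ)=w$, the complex $K$ is homotopy equivalent to $\Cone(W_0\to Q_\natural)$. More precisely, a choice of cycles in $Q_\natural$ representing $T_A$ gives a homotopy equivalence $T_A\to K$. The quotient of $K$ by positive height is $\Cone(W_0\to Q_\natural)$, which retracts onto $T_A$. We let $K'$ be the kernel of the resulting projection $K\to T_A$.
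\end{proof}

\subsection{A resolution of the symmetric power}

Let $\cE$ be the height completion of the algebra
\[ \Gamma\big(\cO(J)\otimes\End(V^{\otimes N})\big)\otimes\rS(W[1]). \]
We extend $\del$ by sending the generator corresponding to $w\in W$ to $\widetilde w^\circ$. By \eqref{eq:words}, $\cE$ is the completion of $\Sym^NJ\otimes\rS(K)$. The sum $\mathbf c=c_1+\cdots+c_N$ of the ghosts on the $N$ factors is an $\fS_N$-invariant Maurer-Cartan element. We give $\cE$ the differential $\del+[\mathbf c,-]$, which is $\nabla$ on each copy of $J$.

\begin{proposition}\label{prop:resolution}
Killing $I$ and $K'$ and applying $Q\to A$ gives a quasi-isomorphism of dg algebras
\[ \cE\longrightarrow\Sym^NA\otimes\rS(T_A). \]
\end{proposition}

\begin{proof}
Let $h$ be the contracting homotopy of $K'$. Extending it as a derivation and dividing by $r$ contracts $\rS^r(K')$ for $r\ge1$. This homotopy is continuous uniformly in $r$. To see this, given $M$, choose $M'$ such that $h$ takes height $\ge M'$ to height $\ge M$. In a product of height $\ge M+M'$, either the factor on which $h$ acts has height $\ge M'$, or the other factors have total height $\ge M$. In both cases the result has height $\ge M$.

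So $\rS(K')$ contracts continuously onto $\kk$. By Lemma \ref{lem:contract}, $J^{\otimes N}$ contracts continuously onto $Q^{\otimes N}$. These homotopies extend to the completion and contract $\cE$ onto $\Sym^NQ\otimes\rS(T_A)$.
\end{proof}

\section{The formality morphism}

\begin{proposition}\label{prop:action}
Polydifferential operators on $\cO$ act on $\cE$ through a morphism of dg Lie algebras $|D|[1]\to C^*(\cE)[1]$.
\end{proposition}

\begin{proof}
We have $\cO(J)=\cO\otimes\cO(\Omega^\bullet\tQ)$. So $\cE$ is the completion of $\Gamma(\cO\otimes E)$, where
\[ E=\cO(\Omega^\bullet\tQ)\otimes\End(V^{\otimes N})\otimes\rS(W[1]). \]
A cochain $\Phi$ on $\cO$ extends to $\cO\otimes E$ by multiplying the $E$-components of its arguments in order. This extension respects insertion of cochains and takes the product to the product. Extended cochains commute with all derivations of $E$.

An operator of order $r$ lowers height by at most $r$, so it extends to the completion. An element of $|D|$ is a sum $\sum_{g\ge-a}\Phi_g$, where each $\Phi_g$ has finite order and finitely many arities. The values of $\Phi_g$ contain at least $g$ ghosts, and so have height at least $g$. The sum therefore converges uniformly to a continuous cochain on $\cE$, and brackets of such sums can be computed term by term.

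The differential $\del$ of $\cE$ is the differential of $\cO$ plus a convergent sum of derivations of $E$. This is where we use that the lifts $\widetilde w^\circ$ involve only the first factor of $J$. We obtain a morphism of dg Lie algebras to the Hochschild cochains of $(\cE,\del)$. Finally we twist by $\mathbf c$:
\[ \Phi^{\mathbf c}(e_1,\dots,e_p)=\sum\pm\,\Phi(\mathbf c,\dots,\mathbf c,e_1,\mathbf c,\dots,\mathbf c,e_p,\mathbf c,\dots,\mathbf c). \]
The sum is finite for each $\Phi_g$, and converges as before. Twisting is the exponential of the bracket with the length zero cochain $\mathbf c$. So it preserves brackets and replaces $\del$ by $\del+[\mathbf c,-]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Propositions \ref{prop:pol}, \ref{prop:formality}, \ref{prop:action} and \ref{prop:resolution} give the composite
\[ \cU:\ \fp(A)\to|\Pol|[1]\to|D|[1]\to C^*(\cE)[1]\simeq C^*\big(\Sym^NA\otimes\rS(T_A)\big)[1]. \]

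We compute its linear term in the complex $\Hom(\sC^{\otimes N},\Sym^NA)$ of Section \ref{sec:higher}. A cochain on $\cE$ is sent there in three steps. We restrict its inputs to $Q^{\otimes N}$, project its output to $\Sym^NA$, and insert in each argument the twisting cochain $\sC^{\otimes N}\to Q^{\otimes N}$. This twisting cochain is the sum over the $N$ factors of $\rho$ on nonempty words, and twisting by $\mathbf c$ supplies the empty words. So for a $p$-vector field $\pi$, the cochain $\hkr(\pi)$ is sent to the projection of
\begin{equation}\label{eq:linear}
\pm\frac1{p!}\sum_{i_1,\dots,i_p=1}^N\pi(\rho_{i_1},\dots,\rho_{i_p}),
\end{equation}
where $\rho_i$ denotes $\rho$ on the $i$th factor. Each term involves only permutations of the set $\{i_1,\dots,i_p\}$.

Take $\pi=\widehat\phi$, and consider the terms with distinct indices. The projection kills $\rho(w)$ unless $w$ has length one. In \eqref{eq:hat}, only the factorizations with all $w'_l$ and $w'''_l$ empty survive. These give $\phi$ on each cyclic order of the indices, so their sum is a nonzero multiple of $\sigma_N(\phi)$. The terms with a repeated index move fewer than $k$ letters. So do the terms coming from $\pi_{k-2},\pi_{k-4},\dots$ in Proposition \ref{prop:formality}.

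For $k=1$ there are no such terms. For $k=2$, a repeated index contracts $j_1$ with $i_2$ in \eqref{eq:hat}. This produces a closed word, which the projection kills. The function $\pi_0$ is projected to a multiple of the unit.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:quant}]
Apply $\cU$ to the Maurer-Cartan element \eqref{eq:MC}, using $A\otimes\Cl$ if $d$ is odd. The result is a curved $A_\infty$-deformation of the symmetric power. Its first-order class is $\epsilon_2\sigma_N(m_{(2)})$ plus a multiple of the unit. The unit is a central cocycle in the Lie algebra of normalized cochains, so we may subtract that term. Then we rescale $\hbar$.
\end{proof}

\section{Examples}

\subsection{Varieties with an anticanonical section}

Let $Y$ be a smooth projective variety of dimension $d$, and $A_Y$ the dg algebra of endomorphisms of a generator of its derived category. Then $A_Y$ is smooth and proper, and $\Sym^NA_Y$ describes the quotient stack $[Y^N/\fS_N]$. By \cite[Sec.~5.2]{KTV}, each section $s$ of $\omega_Y^{-1}$ is the component $m_{(2)}$ of a pre-CY structure of dimension $d$ on $A_Y$. Corollary \ref{cor:quant} now gives:

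\begin{corollary}
If $d$ is even, then for every $s\in H^0(Y,\omega_Y^{-1})$ the class $\sigma_N(s)\in HH^d([Y^N/\fS_N])$ extends to a deformation over $\kk[[\hbar]]$, with $\deg\hbar=2-d$. If $d$ is odd, the same holds for $\Sym^N(A_Y\otimes\Cl)$.
\end{corollary}

\subsection{Calabi-Yau algebras with no quantization}

A smooth Calabi-Yau structure of dimension $d$ is a negative cyclic class whose image $\omega\in HH_d(A)$ gives an isomorphism $A^![d]\to A$. Here $A^e=A\otimes A^{op}$ and $A^!=\RHom_{A^e}(A,A^e)$. In particular $B\omega=0$. Every such structure gives a pre-CY structure with $m_{(2)}$ inverse to $\omega$ \cite{KTV2}.

\begin{proof}[Proof of Theorem \ref{thm:anomaly}]
Put $\sigma=\sigma_2(m_{(2)})$, and let $\tau\in\fS_2$ be the flip. The deformation extends to second order exactly when $[\sigma,\sigma]=0$. This bracket lies in the summand of the identity permutation. On that summand, cap product with $\omega\otimes\omega$ is injective because $\omega$ is nondegenerate. Write $\iota$ for cap product with the even class $\sigma$. The Cartan identity of noncommutative calculus \cite{TT} gives
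\begin{equation}\label{eq:cartan}
[\sigma,\sigma]\cap(\omega\otimes\omega)=\pm\big(B\iota^2-2\iota B\iota+\iota^2B\big)(\omega\otimes\omega).
\end{equation}
We evaluate this in
\[ HH_*(\Sym^2A)=\big(HH_*(A)^{\otimes2}\oplus HH_*(A^{\otimes2},A^{\otimes2}\tau)\big)^{\fS_2}. \]
The Hochschild complex of the second summand is the twofold edgewise subdivision of that of $A$ \cite[Sec.~1]{BHM}. So this summand is $HH_*(A)$, the operator $B$ on it is a nonzero multiple of the usual one, and the flip acts trivially.

Regard an $A^{\otimes2}$-bimodule as an $A^e$-bimodule, by grouping the two actions of each copy of $A$ and using $(A^e)^{op}\cong A^e$. Then $A^{\otimes2}\tau$ becomes the diagonal bimodule $A^e$. The bimodule $A^{\otimes2}$ becomes the external product of the left module $A$ and the right module $A$. Thus $m_{(2)}$ is a pairing between these two modules with values in $A^e$, and $\omega\in A\otimes^{L}_{A^e}A$ is the inverse copairing. Cap product is given by applying the pairing.

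It follows that $\iota(\omega\otimes\omega)$ is the composite $\omega\circ m_{(2)}\circ\omega$, which is $\pm\omega$ in the second summand. Since $B\omega=0$, the last two terms of \eqref{eq:cartan} vanish. Applying $\iota$ once more contracts the pairing with the copairing. The result is, up to sign, the trace $\ch(A)\in HH_0(A^e)$ of the identity of the perfect $A^e$-module $A$.

In this computation $HH_*(A^{op})$ and $HH_*(A)$ are both identified with the homology of $A\otimes^L_{A^e}A$. On Hochschild chains this identification is the reversal
\[ r\big(a_0[a_1|\cdots|a_n]\big)=\pm\,a_0[a_n|\cdots|a_1], \]
whose sign is $(-1)^{n(n+1)/2}$ on elements of degree zero. It commutes with $b$ and anticommutes with $B$ \cite[Sec.~5.2]{Lod}. A Chern character is killed by Connes' operator, so $(B\otimes1+1\otimes B)\ch(A)=0$. Therefore
\[ B\iota^2(\omega\otimes\omega)=\pm(B\otimes1+1\otimes B)(1\otimes r)\ch(A)=\mp2\,(1\otimes r)(1\otimes B)\ch(A). \]
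This proves the first assertion.

For the second we use Efimov's counterexample \cite{Efi}. It provides smooth dg algebras $R_1,R_2$ and a perfect $(R_2,R_1)$-bimodule $M$ with $(1\otimes B)\ch(M)\ne0$. The triangular algebra
\[ R=\begin{pmatrix}R_1&0\\M&R_2\end{pmatrix} \]
is smooth, and $HH_*(R^e)$ is the sum of the four blocks $HH_*(R_i)\otimes HH_*(R_j^{op})$. The component of $\ch(R)$ in the block $(2,1)$ is $-\ch(M)$, and its component in the block $(1,2)$ is zero. Bimodule duality exchanges these two blocks, so $\ch(R^!)$ has no component in the block $(2,1)$.

For even $d$, let $A$ be the Calabi-Yau completion of $R$, that is, the tensor algebra of $R^![d-1]$ over $R$. It is smooth and has a Calabi-Yau structure of dimension $d$ \cite[Erratum, Thm.~1.1]{Kel11}. Its diagonal bimodule is the cone of
\[ A\otimes_RR^![d-1]\otimes_RA\to A\otimes_RA. \]
Hence the augmentation $A\to R$ takes $\ch(A)$ to $\ch(R)+\ch(R^!)$. In the block $(2,1)$, the image of $(1\otimes B)\ch(A)$ is $-(1\otimes B)\ch(M)$, which is not zero.
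\end{proof}

\end{document}
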